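\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Hp}{{\mathcal H}^{\varphi}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Hausdorff measure of the Thue-Morse spectrum]
{Exact Hausdorff measure of the spectrum of the Thue-Morse Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every nonzero coupling, we show that the spectrum of the Thue-Morse
Hamiltonian has positive and finite Hausdorff measure for the gauge
$r\sqrt{\log(1/r)\log\log\log(1/r)}$, and we express this measure through the
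trace polynomials. We also show that the $r$-neighborhood of the spectrum has
length comparable to $(\log(1/r))^{-1/2}$. These results sharpen the theorem of
Liu and Lv that the spectrum has dimension one.
\end{abstract}

\maketitle

\section{Introduction}

The spectral theory of the Thue-Morse potential rests on a recurrence for traces
of transfer matrices, which goes back to \cite{AP,B}. We begin with the
definitions. For $n\ge1$, put $v(n)=1$ if the binary expansion of $n-1$ has an even
number of ones, and $v(n)=-1$ otherwise; put $v(1-n)=v(n)$. For
$\lambda,E\in\R$ let
$$
T_k=\begin{bmatrix}E-\lambda v(k)&-1\\1&0\end{bmatrix},\qquad
h_n(E)={\rm tr}\,(T_{2^n}\cdots T_1).
$$
The {\it trace polynomials} $h_n$ satisfy
\begin{equation}\label{rec}
\begin{gathered}
h_1=E^2-\lambda^2-2,\qquad h_2=h_1^2-2-4\lambda^2,\\
h_{n+1}=h_{n-1}^2(h_n-2)+2\qquad(n\ge2).
\end{gathered}
\end{equation}

\subsection{Deviation from the cosine sequence}\

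If $\lambda=0$, then $h_{n+1}=h_n^2-2$, and so $h_n(2\cos x)=2\cos2^nx$. For
general $\lambda$, the failure of this relation is measured by the
{\it deviation}
$$
d_n:=h_n^2-2-h_{n+1}.
$$
By \eqref{rec}, $d_1=4\lambda^2$ and $d_{n+1}=(2-h_{n+1})d_n$. As long as $d_n$ is
small, $\log d_n$ is close to a Birkhoff sum of the mean zero function
$\log(4\sin^2\pi x)$ under the doubling map. This is the starting point of Liu and
Lv \cite{LL}.

\subsection{A conservation law}\

Let $\lambda\ne0$ and $\Omega_\lambda:=\{E\in\R:h_2(E)\le2\}$. This set consists of
two intervals, and $d_n\ge0$ on it. We will see that for every $n\ge1$,
$$
\int_{\Omega_\lambda}\log\Big(1+\frac4{d_n(E)}\Big)
\frac{2|E|\,dE}{\sqrt{2-h_2(E)}}=2\pi\log(1+\lambda^{-2}),
$$
and that the measures $\log(1+4/d_n)\,dE$ converge. No smallness of $d_n$ is
needed for this. The purpose of the paper is to identify the limit as a Hausdorff
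measure.

\subsection{Application to the spectrum}\

The {\it Thue-Morse Hamiltonian} acts on $\ell^2(\Z)$ by
$$
(H_\lambda\phi)(n)=\phi(n+1)+\phi(n-1)+\lambda v(n)\phi(n).
$$
The only fact about its spectrum that we use is the following one from \cite{LQ2}
(see also \cite{LQY,LL}):
\begin{equation}\label{spec}
\sigma(H_\lambda)=\bigcap_{n\ge1}\{E\in\R:\ |h_n(E)|\le2\ \text{ or }\
|h_{n+1}(E)|\le2\}.
\end{equation}
For small $r>0$ define
$$
\varphi(r):=r\sqrt{\log\frac1r\,\log\log\log\frac1r},\qquad\text{and put}\qquad
\kappa:=\frac1\pi\sqrt{\frac{\log2}2}.
$$
Let $\Hp(A)=\lim_{\delta\to0}\inf\sum_i\varphi(|I_i|)$, the infimum being over
countable covers of $A$ by intervals $I_i$ of length less than $\delta$.

\begin{thm}\label{main}
Let $\lambda\ne0$.

{\rm(i)} For every open interval $U$ that meets $\sigma(H_\lambda)$,
$$
0<\Hp(\sigma(H_\lambda)\cap U)\le\Hp(\sigma(H_\lambda))<\infty .
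$$

{\rm(ii)} The spectrum lies in $\Omega_\lambda$, and for every interval
$U\subset\Omega_\lambda$,
$$
\Hp(\sigma(H_\lambda)\cap U)=\kappa\lim_{n\to\infty}\int_U
\log\Big(1+\frac4{d_n(E)}\Big)dE .
$$

{\rm(iii)} The following identity holds:
$$
\int_{\sigma(H_\lambda)}\frac{2|E|}{\sqrt{4E^2-(E^2-\lambda^2)^2}}\,d\Hp(E)
=\sqrt{2\log2}\;\log(1+\lambda^{-2}).
$$
\end{thm}

\begin{thm}\label{mink}
For every $\lambda\ne0$ there is $C>1$ such that, for all small $r>0$,
$$
\frac{C^{-1}}{\sqrt{\log(1/r)}}\le
\big|\{E:\dist(E,\sigma(H_\lambda))\le r\}\big|\le\frac{C}{\sqrt{\log(1/r)}} .
$$
\end{thm}

\begin{rem}
The spectrum is known to have Lebesgue measure zero \cite{B,BG,Lenz}. Liu and Qu
\cite{LQ1} bounded its Hausdorff dimension from below by a positive absolute
constant, and in \cite{LQ2} they obtained the value $\log2/(140\log2.1)$. The
closest result to ours is the recent theorem of Liu and Lv \cite{LL} that
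$\dim_H\sigma(H_\lambda)=1$ for all $\lambda$. Since $\varphi(r)=o(r^s)$ for every
$s<1$, Theorem \ref{main}(i) contains that theorem, and our proof does not use it.
To our knowledge, neither the exact gauge nor the rate in Theorem \ref{mink} was
known.
\end{rem}

\begin{rem}\label{coupling}
For the Fibonacci Hamiltonian, the dimension of the spectrum tends to zero as the
coupling grows \cite{DEGT}. For $H_\lambda$ the dimension does not see the
coupling, but $\Hp$ does. We will check in Section \ref{sec-5} that
$$
\Hp(\sigma(H_\lambda))\le\sqrt{2\log2}\,\log(1+\lambda^{-2}),\qquad
\big|\Hp(\sigma(H_\lambda))-4\kappa\log(1+\lambda^{-2})\big|\le14\kappa .
$$
Thus the measure is $O(\lambda^{-2})$ as $|\lambda|\to\infty$, and is asymptotic to
$8\kappa\log(1/|\lambda|)$ as $\lambda\to0$.
\end{rem}

\begin{rem}
Here is the plan of the proof. We rewrite \eqref{rec} as a recurrence for two
bounded analytic functions, which behave like a transmission amplitude and a
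squared reflection amplitude. Cauchy's theorem then produces a measure $\mu$ whose
support corresponds to the spectrum. The dyadic densities of $\mu$ form a
martingale, which resembles a random walk killed at zero. We bound its survival
probability on the whole spectrum, including the part where the traces are
unbounded \cite{LQY}, and we prove a law of the iterated logarithm at
$\mu$-typical points.

Several ideas come from earlier work. Lemma \ref{germ} is a form of the convergence
of germs in \cite{LQ1}. The role of the Birkhoff sums above was found in \cite{LL},
and the law of the iterated logarithm for such sums under Lebesgue measure is
studied in \cite{AHL}. The gauge $\varphi$, and the use of dyadic martingales to
reach it, come from Makarov's work on Bloch functions and Zygmund measures
\cite{M}. We do not apply his theorems, which concern bounded increments.
\end{rem}

Section \ref{sec-2} constructs $\mu$. Section \ref{sec-3} shows that the points of
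the spectrum where $\mu$ has small density are negligible. Section \ref{sec-4}
computes the density at typical points, and Section \ref{sec-5} proves the two
theorems. Throughout, $\lambda\ne0$ is fixed, and $C$ denotes constants that may
depend on $\lambda$. We write $\langle g\rangle_I$ for the mean of $g$ over an
interval $I$. Norms in $L^2(I)$ and $L^4(I)$ refer to normalized Lebesgue measure.

\section{A measure supported on the spectrum}\label{sec-2}

Let $\HH=\{z=x+iy:y>0\}$. We will often use three consequences of the Herglotz
representation of a positive harmonic function $g$ on $\HH$:
\begin{equation}\label{harnack}
\begin{gathered}
g(x+iy)/y\ \text{ is nonincreasing in }y,\qquad
y\,g(x+iy)\ \text{ is nondecreasing in }y,\\
g(x'+iy)\le3g(x+iy)\quad\text{if }|x-x'|\le y.
\end{gathered}
\end{equation}

\subsection{A change of variable}\

Put $\rho=\sqrt{1+\lambda^2}$ and $E(x)=\sqrt{\rho^2+1+2\rho\cos x}$. Let
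$F(c,s)=(1-2s^2,2cs)$, and define
$$
(c_n(z),s_n(z)):=F^n(\rho\cos z,\rho\sin z),\qquad u_n:=c_n^2+s_n^2-1\qquad(n\ge0).
$$
The functions $c_n,s_n$ are real trigonometric polynomials of degree at most $2^n$.
A direct computation with \eqref{rec} gives
\begin{equation}\label{un}
h_{n+1}(\pm E(x))=2c_n(x),\quad d_{n+1}(\pm E(x))=4u_n(x),\quad
u_n=\lambda^2\prod_{k<n}4s_k^2 .
\end{equation}
We have $\Omega_\lambda=\{|h_1|\le2\rho\}=\pm E([0,\pi])$. Outside this set
$|h_1|>2$ and $h_2>2$. Hence by \eqref{spec},
\begin{equation}\label{Lambda}
\begin{gathered}
\sigma(H_\lambda)=\pm E(\Lambda\cap[0,\pi]),\\
\Lambda:=\{x\in\R:\min(|c_n(x)|,|c_{n+1}(x)|)\le1\text{ for all }n\ge0\}.
\end{gathered}
\end{equation}
On $\R$, the conditions $|c_{n+1}|\le1$ and $|s_n|\le1$ are equivalent.

Now define
$$
t_n:=\frac1{c_n-is_n}=\frac{c_n+is_n}{1+u_n},\qquad q_n:=u_nt_n^2 .
$$
The identities $c_{n+1}-is_{n+1}=(c_n-is_n)^2-u_n=1-2is_n(c_n-is_n)$ and
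$u_{n+1}=4s_n^2u_n$ give the basic recurrence
\begin{equation}\label{tq}
t_{n+1}=\frac{t_n^2}{1-q_n},\qquad q_{n+1}=-q_n(1-t_{n+1})^2 .
\end{equation}
With $w=e^{iz}$, it starts from $t_0=w/\rho$ and $q_0=\lambda^2w^2/\rho^2$.

\begin{lem}\label{schur}
{\rm(i)} For $y\ge0$ we have $|t_n(x+iy)|\le e^{-2^ny}$ and $|q_n(x+iy)|\le e^{-2y}$.

{\rm(ii)} Each of $c_n,s_n$ has $2^{n+1}$ zeros per period. These zeros are real
and simple, and those of $c_n$ and $s_n$ interlace.

{\rm(iii)} The set $\{z\in\C:s_n(z)\in[-1,1]\}$ is a union of real intervals, called
the bands of $s_n$. They have disjoint interiors, and $s_n$ maps each of them
monotonically onto $[-1,1]$.
\end{lem}

\begin{proof}
On $\R$ we have $u_n\ge0$, and so
$$
|t_n|^2=\frac1{1+u_n}\le1,\qquad |q_n|=\frac{u_n}{1+u_n}<1.
$$
We claim that $t_n/w^{2^n}$ and $q_n/w^2$ are holomorphic in $w$ on a neighborhood
of $|w|\le1$, and that the first has no zero in $|w|\le1$. This holds for $n=0$. If
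it holds for $n$, then $|q_n|<1$ on $|w|\le1$ by the maximum principle, and
\eqref{tq} gives the claim for $n+1$. The maximum principle now gives (i).

By the claim, a continuous argument of $c_n+is_n$ increases by $2^{n+1}\pi$ over a
period. By the degree bound it takes each value in $\frac\pi2\Z$ exactly once,
which proves (ii). At the zeros of $c_n$ we have $|s_n|\ge1$, with alternating
signs. So $s_n$ takes each value in $(-1,1)$ at $2^{n+1}$ real points per period,
and hence nowhere else. Since $s_n$ is an open map, (iii) follows.
\end{proof}

Let $Z_n$ be the zero set of $s_n$. Then $Z_{n+1}$ is obtained from $Z_n$ by adding
one point between any two consecutive points. By (ii), both $c_n$ and $s_n$ are
constant multiples of products of factors $\sin\frac{z-x_j}2$ with $x_j$ real.
Therefore
\begin{equation}\label{mono}
|c_n(x+iy)|,\ |s_n(x+iy)|,\ |u_n(x+iy)|\quad\text{are nondecreasing functions of }|y|,
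\end{equation}
and for $x_0\in Z_n$ and real $x\notin Z_n$,
\begin{equation}\label{convex}
(-\log|s_n|)''(x)\ge(x-x_0)^{-2}.
\end{equation}

\begin{lem}\label{band}
Every band $B$ of $s_n$ has length at most $\pi2^{-n}$, and contains a point $x_B$
such that $|s_n(z)|\le\exp(3\pi R/|B|)$ whenever $|z-x_B|\le R$.
\end{lem}

\begin{proof}
Let $\gamma=\log|s_n+\sqrt{s_n^2-1}|$, with the branch for which $\gamma\ge0$. By
Lemma \ref{schur}(iii), $\gamma$ is positive and harmonic in $\HH$, and
$|s_n|\le e^\gamma$. In the interior of $B$, the quotient $\gamma(x+iy)/y$ tends to
$|s_n'|/\sqrt{1-s_n^2}$ as $y\to0$. This limit has integral $\pi$ over $B$, so it is
at most $\pi/|B|$ at some point $x_B$. By \eqref{harnack},
$\gamma(x_B+iy)\le\pi y/|B|$ for all $y>0$. Letting $y\to\infty$ gives
$2^n\le\pi/|B|$. Also $\gamma(x+iR)\le3\pi R/|B|$ for $|x-x_B|\le R$, and
\eqref{mono} finishes the proof.
\end{proof}

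The bands of $s_n$ and $s_{n+1}$ together cover $\Lambda$. Consequently
\begin{equation}\label{dense}
\dist(x,Z_{n+1})\le\pi2^{-n}\qquad(x\in\Lambda).
\end{equation}
We also need the following version of the convergence theorem for germs in
\cite{LQ1}.

\begin{lem}\label{germ}
Let $c,s$ be holomorphic near $0$, with $c=1+O(z^2)$ and $s=\alpha z+O(z^2)$. Then
$F^j(c(2^{-j}z),s(2^{-j}z))\to(\cos\alpha z,\sin\alpha z)$ locally uniformly on $\C$
as $j\to\infty$.
\end{lem}

\begin{proof}
We have $F(\cos z,\sin z)=(\cos2z,\sin2z)$, and $F$ is $3$-Lipschitz in a ball around
$(1,0)$. Let $z$ lie in a small fixed disc around $0$, and let $j$ be large. By
induction on $k\le j$, the $k$-th iterate of $(c(2^{-j}z),s(2^{-j}z))$ stays in the
ball and is within $O(3^k4^{-j})$ of $(\cos2^{k-j}\alpha z,\sin2^{k-j}\alpha z)$.
This gives convergence in the small disc. Each application of $F$ doubles the radius
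of the disc of convergence.
\end{proof}

\subsection{Construction of the measure}\

On $\R$ define
$$
V_n:=-\log|q_n|=\log(1+1/u_n)\ge0,\qquad f_k:=-2\log|1-t_k| .
$$
By \eqref{tq},
$$
V_n=V_0+\sum_{k=1}^nf_k,\qquad V_0=\log(1+\lambda^{-2}).
$$
The function $\log(1-t_k)$ is holomorphic in $\HH$ and has only logarithmic
singularities on $\R$. Its imaginary part is bounded by $\pi/2$. So $f_k$ is
conjugate to a function bounded by $\pi$, and its BMO norm is bounded by an absolute
constant \cite[Chapter VI]{G}. In particular, for all $k$ and all intervals
$I'\subset I$,
\begin{equation}\label{bmo}
\|f_k-\langle f_k\rangle_I\|_{L^4(I)}\le C,\qquad
|\langle f_k\rangle_{I'}-\langle f_k\rangle_I|\le C\big(1+\log(|I|/|I'|)\big).
\end{equation}
On $\HH$ we will use the positive harmonic functions
$$
\ell_n:=-\log|t_n|,\qquad G_n:=-\log|q_n|=V_0+2y-2\sum_{k=1}^n\log|1-t_k| .
$$
By Lemma \ref{schur}(i), $G:=\lim G_n$ exists.

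\begin{prop}\label{measure}
The measures $V_n\,dx$ converge weakly to an even, $2\pi$-periodic, positive measure
$\mu$ without atoms. It has the following properties.

{\rm(i)} $\mu([0,\pi])=\pi V_0$, and for every bounded interval $I$,
\begin{equation}\label{tail}
\Big|\int_If_n\,dx\Big|\le7\cdot2^{-n},\qquad
\Big|\mu(I)-\int_IV_n\,dx\Big|\le7\cdot2^{-n}.
\end{equation}

{\rm(ii)} For $0<y\le1/2$,
$$
\frac{\mu([x-y,x+y])}{2\pi y}\le G(x+iy)\le C\log^2(1/y).
$$

{\rm(iii)} The support of $\mu$ is $\Lambda$.
\end{prop}

\begin{proof}
Apply Cauchy's theorem to $\log(1-t_k)$ on the half-strip above $I$. By Lemma
\ref{schur}(i),
$$
\Big|\int_If_k\,dx\Big|\le4\int_0^\infty-\log(1-e^{-2^ky})\,dy
=\frac{2\pi^2}3\,2^{-k}.
$$
Hence the functions $\int_0^xV_n$ converge uniformly. This gives $\mu$ and
\eqref{tail}. If $I$ is a period, the two vertical sides cancel and $\int_If_k=0$.
Since $V_n$ is even, (i) follows.

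The function $G_n-2y$ is the Poisson integral of $V_n$, so $G-2y$ is the Poisson
integral of $\mu$. This gives the first inequality in (ii). The second follows from
$$
G\le V_0+2y-2\sum_{k\ge1}\log(1-e^{-2^ky}).
$$

If $x\notin\Lambda$, then for some $n$ we have $|c_n|>1$ and $|s_n|>1$ near $x$. By
induction, $|c_k|>1$ and $|s_k|\ge2^{k-n}$ there for all $k\ge n$. So $V_k\to0$
uniformly near $x$, and $x$ is not in the support. Conversely, let $x_0\in Z_k$.
Lemma \ref{germ} applies to $(c_{k+1},s_{k+1})(x_0+\cdot)$. It shows that
$\sup u_n\to0$ on $[x_0,x_0+2^{-n}]$, so this interval has positive measure for large
$n$ by \eqref{tail}. By \eqref{dense}, the support contains $\Lambda$.
\end{proof}

Parts (ii) and (iii), with the mass distribution principle, already show that the
spectrum has dimension one. For the finer result we need a version of \eqref{tail}
that is adapted to the local scale.

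\begin{lem}\label{local}
Suppose that $|t_n(z_0)|\le1/10$ and $|q_n(z_0)|\le1/10$ at $z_0=x_0+iy_0\in\HH$.
Then for every interval $I\subset[x_0-y_0,x_0+y_0]$,
$$
\Big|\mu(I)-\int_IV_n\,dx\Big|\le C_0y_0,
$$
where $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
By \eqref{tq} and induction, for $k\ge n$ we have
$$
|t_k(z_0)|\le\tfrac12\,5^{-2^{k-n}},\qquad
|q_k(z_0)|\le\tfrac1{10}\prod_{n<j\le k}(1+|t_j(z_0)|)^2\le\tfrac12 .
$$
Thus $\ell_k(z_0)\ge2^{k-n}$. By \eqref{harnack},
$|t_k(x+iy)|\le\exp(-2^{k-n}y/(3y_0))$ on the rectangle $I\times(0,y_0]$. Cauchy's
theorem on this rectangle gives $|\int_If_k|\le C2^{n-k}y_0$ with an absolute $C$.
Now sum over $k>n$.
\end{proof}

\section{Gaps, oscillation and the exceptional set}\label{sec-3}

For $n\ge0$, let $\D_n$ be the family of half-open dyadic intervals of length
$2^{-n}$ in $X:=[0,4)$. Let $I_n(x)\in\D_n$ be the one containing $x$. Define
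$$
M(I):=\frac{\mu(I)}{|I|},\qquad M_n(x):=M(I_n(x)),\qquad
K_n:=\bigcup\{I\in\D_n:I\cap\Lambda\ne\emptyset\}.
$$
Under Lebesgue measure, $(M_n)$ is a nonnegative martingale, and $M_n=0$ outside
$K_n$.

\subsection{Birth of a gap or of an oscillation}\

The next proposition is our only tool at places where the deviation is not small.

\begin{prop}\label{dich}
There is $m\ge1$ such that every $I\in\D_n$, $n\ge0$, contains some
$I'\in\D_{n+m}$ with
$$
I'\cap\Lambda=\emptyset\qquad\text{or}\qquad|M(I')-M(I)|\ge1 .
$$
\end{prop}

\begin{proof}
Suppose not. Then for every $m\ge10$ there is a dyadic interval $J=J_m$ such that
every dyadic $I'\subset J$ of length $2^{-m}|J|$ satisfies
\begin{equation}\label{contra}
I'\cap\Lambda\ne\emptyset,\qquad|M(I')-M(J)|<1 .
\end{equation}
By averaging, \eqref{contra} also holds for all longer dyadic $I'\subset J$.

\smallskip
\noindent{\bf Step 1: compactness.}
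Let $J^\circ$ be the closed middle half of $J$. Let $n=n(m)$ be the least integer
for which $Z_n$ has at least two points in $J^\circ$. It exists by \eqref{dense}, and
$n\ge1$ because $Z_0=\pi\Z$. By interlacing, each of $s_n,\dots,s_{n+3}$ has at most
$31$ zeros in $J^\circ$, and hence at most $33$ bands that meet $J^\circ$.

For $k=n,n+1,n+2$, the set $\Lambda\cap J^\circ$ is therefore covered by at most $66$
bands of $s_k$ and $s_{k+1}$ that meet $J^\circ$. One of them has length at least
$|J|/200$. Otherwise they would leave uncovered an interval in $J^\circ$ longer than
$|J|/400$, contrary to \eqref{contra}.

Choose $x_m\in Z_n\cap J^\circ$, and write $\tilde g(z)=g(x_m+|J|z)$. Apply Lemma
\ref{band} and pass to a subsequence of $m$. Then for each $k=n,n+1,n+2$, one of the
sequences $\tilde s_k,\tilde s_{k+1}$ is locally bounded on $\C$. Thus, for $k=n$ or
for $k=n+1$, the sequence $\tilde s_k$ is locally bounded, and so is one of
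$\tilde s_{k+1},\tilde s_{k+2}$. We may assume that $\tilde s_k$ converges. The limit
of $1-2\tilde s_k^2$ equals $1$ at the origin, and
$$
\tilde s_{k+2}=2\tilde s_{k+1}(1-2\tilde s_k^2).
$$
So in either case $\tilde s_{k+1}$ is bounded on circles that avoid the zeros of that
limit. By the maximum principle it is locally bounded.

Along a further subsequence, $(\tilde c_{k+1},\tilde s_{k+1})$ converges to a pair
$(c,s)$ of real entire functions, with $c=1+O(z^2)$ and $s(0)=0$. Between two zeros
of $s_{k+1}$ in $J^\circ$ there is a point where $|s_{k+1}|\ge1$. Hence $s\not\equiv0$,
and $c-is$ is not constant. By Lemma \ref{schur}(i), $|c-is|\ge1$ on $\HH$, while
$(c-is)(0)=1$. This forces $\alpha:=s'(0)>0$, since otherwise the first nonconstant
Taylor term of $c-is$ would have negative real part along some ray in $\HH$.

\smallskip
\noindent{\bf Step 2: oscillation.}
Put $N=k+1+j$ and $r=2^{-j}|J|/\alpha$. Take $j$ large, and then $m$ large in terms
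of $j$. By Lemma \ref{germ}, $(c_N,s_N)(x_m+rz)$ is as close as we wish to
$(\cos z,\sin z)$ on $|z|\le4$. Since $e^{-3}<1/10$, Lemma \ref{local} applies to
$t_N,q_N$ at the point $x_m+3ir$. Moreover, on $I^*:=(x_m,x_m+r]\subset J$ we have
$u_N\le1$, and $s_N\ne0$ by Hurwitz's theorem. So $u_N\ne0$ on $I^*$.

Let $g=-\log u_N$. The point $x_m$ is a zero of $s_l$ for every $l\ge n$. By
\eqref{un} and \eqref{convex}, $g''\ge2j/r^2$ on $I^*$. Choose three consecutive
dyadic intervals $I^1,I^2,I^3\subset I^*$ of the same length in $(r/10,r/5]$. Then
$$
\langle g\rangle_{I^1}-2\langle g\rangle_{I^2}+\langle g\rangle_{I^3}\ge j/50 .
$$
On $I^*$ we have $|V_N-g|\le1$. So Lemma \ref{local} gives
$|M(I^l)-\langle g\rangle_{I^l}|\le30C_0+1$ for $l=1,2,3$. If $j$ was chosen large
enough, then
$$
M(I^1)-2M(I^2)+M(I^3)>4 .
$$
For large $m$, this contradicts \eqref{contra}.
\end{proof}

\subsection{Survival and growth of the martingale}\

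Fix $m$ as in Proposition \ref{dich}, and put $b=2^m$. The $b$ intervals of
$\D_{n+m}$ inside $I\in\D_n$ will be called the {\it children} of $I$. In the next
two proofs we use normalized Lebesgue measure on $I$, and we write $Y_j=M_{n+jm}$.
The first proof adapts the usual hitting time argument for nonnegative martingales
(compare \cite[Chapter 17]{LPW}).

\begin{lem}\label{survive}
For $I\in\D_n$ and $N\ge1$,
$$
|K_{n+N}\cap I|\le C\big(\mu(I)N^{-1/2}+|I|N^{-1}\big).
$$
\end{lem}

\begin{proof}
The sets $K_n$ decrease, so it suffices to treat $N=jm$. We may assume
$Y_0<\sqrt j$, since otherwise the bound is trivial. Let $\tau$ be the first $l$ such
that $Y_l\ge\sqrt j$ or $x\notin K_{n+lm}$. By Proposition \ref{dich}, on
$\{\tau>l\}$ the process $Y_l^2+{\bf 1}_{X\setminus K_{n+lm}}$ increases by at least
$1/b$ in conditional mean at the next step. Also $Y_{j\wedge\tau}\le b\sqrt j$,
because $Y_{l+1}\le bY_l$. Therefore
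$$
b^{-1}\E(j\wedge\tau)\le\E Y_{j\wedge\tau}^2+1\le b\sqrt j\,Y_0+1 .
$$
If $x\in K_{n+jm}$, then $\tau\ge j$ or $\sup_lY_l\ge\sqrt j$. By the inequalities of
Markov and Doob, these events have probabilities at most $b(b\sqrt jY_0+1)/j$ and
$Y_0/\sqrt j$.
\end{proof}

In particular, for $n\ge1$ and $\eta>0$,
\begin{equation}\label{Kn}
|K_n|\le Cn^{-1/2},\qquad
\mu\Big\{x\in X:\inf_{k\ge n}M_k(x)<\eta\Big\}\le C\eta\,n^{-1/2}.
\end{equation}
For the second bound, decompose the set into maximal dyadic intervals of length at
most $2^{-n}$ with $M<\eta$. Those of positive measure lie in $K_n$.

\begin{lem}\label{climb}
There are $A\ge1$ and $p_0\in(0,1)$ such that, if $I\in\D_n$, $M(I)\ge1$ and $d\ge1$,
then
$$
\mu\Big\{x\in I:\max_{n\le k\le n+Ad^2}M_k(x)\ge M(I)+d\Big\}\ge p_0\,\mu(I).
$$
\end{lem}

\begin{proof}
Case i: $M(I)<d+1$. Then $M(I)+d<3d$. By Lemma \ref{survive} and $|I|\le\mu(I)$,
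$$
\mu\{x\in I:M_{n+N}<3d\}\le3d\,|K_{n+N}\cap I|\le Cd\,N^{-1/2}\mu(I).
$$
This is at most $\mu(I)/2$ when $N$ is a large constant times $d^2$.

Case ii: $Y_0=M(I)\ge d+1$. Let $\tau$ be the first $l$ such that $Y_l\le Y_0-d$, or
$I_{n+lm}(x)$ has a child with $M\ge Y_0+d$. For $l<\tau$, all the children have
$M<Y_0+d$ and their mean exceeds $Y_0-d$. So they all have $M>Y_0-2bd$, and
$$
-2bd\le Y_{l\wedge\tau}-Y_0<d\qquad(l\ge0).
$$
For $l<\tau$ we also have $Y_l\ge1$. A child disjoint from $\Lambda$ has $M=0$, so by
Proposition \ref{dich} the conditional variance of $Y_{l+1}$ is at least $1/b$. Hence
$\E\tau\le4b^3d^2$. Since $\E Y_\tau=Y_0$, the event $Y_\tau\le Y_0-d$ has probability
at most $1/2$.

Thus, with probability at least $1/4$, the second alternative occurs at a time
$\tau\le16b^3d^2$. With probability at least $1/(4b)$ we have in addition
$Y_{\tau+1}\ge Y_0+d$. The last event is a disjoint union of dyadic intervals with
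$M\ge M(I)$, so its $\mu$-measure is at least $\mu(I)/(4b)$.
\end{proof}

\subsection{Points of small density}\

Put $\psi_n=\sqrt{n\log\log n}$ for $n\ge3$. Note that
\begin{equation}\label{gauge}
\varphi(r)/r\sim\sqrt{\log2}\;\psi_n\qquad(2^{-n-1}\le r\le2^{-n},\ n\to\infty).
\end{equation}

\begin{prop}\label{null}
There is $\delta>0$ such that
$$
\Hp\Big\{x\in\Lambda\cap X:\limsup_{n\to\infty}M_n(x)/\psi_n<\delta\Big\}=0 .
$$
\end{prop}

\begin{proof}
For large $j$, put
$$
n=2^j,\qquad l=\Big\lfloor\frac{\log j}{2\log(1/p_0)}\Big\rfloor,\qquad
d=\sqrt{\frac n{Al}} .
$$
Then $ld>\delta\psi_{2n}$ for some $\delta>0$ independent of $j$. Let $I\in\D_n$ with
$M(I)\ge1$. Apply Lemma \ref{climb} $l$ times, restarting each time from the maximal
dyadic intervals just reached. We obtain a subset of $I$, of measure at least
$p_0^l\mu(I)\ge j^{-1/2}\mu(I)$, on which $\max_{n\le k\le2n}M_k>\delta\psi_{2n}$.

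Fix $n_0\ge3$, and let
$$
W_j=\{x\in X:M_k(x)\le\delta\psi_k\text{ for }n_0\le k\le2^j\}.
$$
This is a union of intervals of $\D_{2^j}$. By the above and \eqref{Kn}, for large
$j$,
$$
\mu(W_{j+1})\le(1-j^{-1/2})\mu(W_j)+C2^{-j/2}.
$$
Iterating from $\lceil j/2\rceil$ to $j$ gives $\mu(W_j)=O(e^{-\sqrt j/3})$.

Now cover $\Lambda\cap W_j$ by the intervals of $\D_{2n}$ in $K_{2n}\cap W_j$, where
$n=2^j$. By \eqref{gauge} and Lemma \ref{survive}, the sum of $\varphi(|I|)$ over this
cover is at most
$$
C\psi_{2n}\big(\mu(W_j)n^{-1/2}+n^{-1}\big)
\le C\sqrt{\log j}\,\big(\mu(W_j)+2^{-j/2}\big).
$$
This tends to zero, so $\Hp(\Lambda\cap\bigcap_jW_j)=0$. Take the union over $n_0$.
\end{proof}

\section{The density at typical points}\label{sec-4}

Call $x\in X$ {\it typical} if, for all large $n$,
\begin{equation}\label{typ}
M_n(x)\ge n^{1/4}\qquad\text{and}\qquad\dist(x,Z_n)\ge n^{-4}2^{-n}.
\end{equation}
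Then $\mu$-almost every $x\in X$ is typical, by the Borel-Cantelli lemma. For the
first condition, use \eqref{Kn} with $n=2^j$ and $\eta=(2n)^{1/4}$. The second fails
at a given $n$ on a set of measure $O(n^{-2})$, by Proposition \ref{measure}(ii) and
Lemma \ref{schur}(ii). A typical point lies in no $Z_n$, because these sets increase.

In Proposition \ref{linear} and Lemma \ref{osc}, constants may also depend on $x$.

\subsection{Convergence towards a pure exponential}\

\begin{prop}\label{linear}
Let $x$ be typical. There is $\theta>0$ such that, with
$\varepsilon_n=\exp(-\theta n^{1/4})$, the following hold for large $n$.

{\rm(i)} $|s_n(z)|\le C$ for complex $z$ with $|z-x|\le2^{-n}$.

{\rm(ii)} There is a real affine function $\omega_n$, with slope in
$[2^{n-1},C2^n]$, such that on $[x-2^{-n},x+2^{-n}]$,
$$
u_n\le\varepsilon_n,\qquad|t_n-e^{i\omega_n}|\le\varepsilon_n .
$$
\end{prop}

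\begin{proof}
By \eqref{tq}, $\ell_{n+1}=2\ell_n+\log|1-q_n|$. By Lemma \ref{schur}(i),
$L:=\lim2^{-n}\ell_n$ exists locally uniformly in $\HH$, and
\begin{equation}\label{L}
L(z)\ge{\rm Im}\,z,\qquad 2^nL-\ell_n=\sum_{k\ge n}2^{n-k-1}\log|1-q_k| .
\end{equation}
Put $\Gamma=\prod_{j\ge0}(1-e^{-2^j})^{-2}$.

\smallskip
\noindent{\bf Claim:} If $2^nL(z)\ge1$ and $\Gamma e^{-G(z)}\le1/10$, then
$$
|q_n(z)|\le\Gamma e^{-G(z)},\qquad|\ell_n(z)-2^nL(z)|\le1/9 .
$$

We prove $|q_k|\le\Gamma e^{-G}$ at $z$ for all $k\ge n$, by downward induction. It
holds for large $k$, since $|q_k|\to e^{-G}$. Suppose that it holds for all indices
$j>k$. Then \eqref{L} gives $\ell_j\ge2^jL-1/9\ge2^{j-k-1}$ for these $j$, and so
$$
|q_k|=e^{-G}\prod_{j>k}|1-t_j|^{-2}\le\Gamma e^{-G}.
$$
The second inequality of the Claim now follows from \eqref{L}.

\smallskip
\noindent{\bf Step 1: smallness on discs.}
By \eqref{typ} and Proposition \ref{measure}(ii), for large $n$,
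$$
G(x+iy)\ge n^{1/4}/(4\pi)\qquad(0<y\le2^{-n}).
$$
We have $2^nL(x+i2^{-n})\ge1$. If $2^nL(x+iy)\ge1$ held for all $0<y\le2^{-n}$, the
Claim would give $q_n(x)=0$, which is false. So there is a largest
$y_n\in(0,2^{-n}]$ with $2^nL(x+iy_n)=1$. The sequence $y_n$ decreases. By the Claim,
$$
G_n(x+iy_n)\ge n^{1/4}/(4\pi)-\log\Gamma,\qquad|\ell_n(x+iy_n)-1|\le1/9 .
$$

Fix $R\ge2$. On the segment $\{\xi+iRy_n:|\xi-x|\le Ry_n\}$, \eqref{harnack} gives
$G_n\ge G_n(x+iy_n)/(3R)$ and $\ell_n\le4R$. So for some $\theta=\theta(R)>0$ and
large $n$, on this segment,
$$
|u_n|=e^{2\ell_n-G_n}\le\varepsilon_n,\quad|c_n-is_n|\le e^{4R},\quad
|c_n+is_n|=|(1+u_n)t_n|\le2 .
$$
By \eqref{mono}, we have $|u_n|\le\varepsilon_n$ and $|c_n|,|s_n|\le C$ on the disc
$B_n=\{|z-x|\le Ry_n\}$. Hence on $B_n$ the function $t_n$ is holomorphic, bounded and
free of zeros, and $|q_n|\le C\varepsilon_n$.

\smallskip
\noindent{\bf Step 2: the size of the discs.}
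Let $g_n=t_n'/t_n$ and $b_n=1/(2^ny_n)\ge1$. Fix a large $N$. The discs $B_n$ are
nested, so for $n>N$ \eqref{tq} gives, on $B_n$,
$$
g_n=2^{n-N}g_N+\sum_{k=N}^{n-1}2^{n-k-1}\frac{q_k'}{1-q_k}.
$$
By Cauchy's estimates, for $|z-x|\le Ry_n/2$,
\begin{equation}\label{gn}
|g_n|\le C2^n\Big(1+\sum_{k=N}^{n-1}\varepsilon_kb_k\Big),\qquad
|g_n'|\le C2^n\Big(1+\sum_{k=N}^{n-1}2^k\varepsilon_kb_k^2\Big).
\end{equation}
Now $|\nabla\ell_n|=|g_n|$ and $\ell_n(x+iy_n)-\ell_n(x)\ge1/2$. Therefore
$b_n\le C(1+\sum_{k=N}^{n-1}\varepsilon_kb_k)$. Since $\sum\varepsilon_k<\infty$, the
discrete Gronwall inequality shows that $b_n$ is bounded.

The numbers $b_n$ do not depend on $R$, so we may now take $R=2\sup b_n$. Then (i)
and the bound for $u_n$ follow from Step 1.

\smallskip
\noindent{\bf Step 3: linearization.}
By \eqref{gn}, on $|z-x|\le2^{-n}$ we have $|g_n|\le C2^n$ and
$|g_n'|\le C4^n\varepsilon_n$. So on this disc,
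$$
\log t_n(z)=\log t_n(x)+g_n(x)(z-x)+O(\varepsilon_n).
$$
At real points $\log|t_n|=O(\varepsilon_n)$, whence
${\rm Re}\,g_n(x)=O(2^n\varepsilon_n)$. At $x+i2^{-n}$ we have $\log|t_n|\le-1$,
whence ${\rm Im}\,g_n(x)\ge2^{n-1}$ for large $n$. Take
$\omega_n(\xi)=\arg t_n(x)+(\xi-x)\,{\rm Im}\,g_n(x)$, and decrease $\theta$ to absorb
the constants.
\end{proof}

\subsection{The quadratic variation}\

Put $\Delta_n=|M_{n+1}-M_n|$ and $Q_n=\sum_{k<n}\Delta_k^2$. On each interval of
$\D_n$, the function $\Delta_n$ is constant, and $M_{n+1}-M_n$ takes the values
$\pm\Delta_n$ on the two halves.

\begin{lem}\label{osc}
Let $x$ be typical and $n$ large. Put $I=I_n(x)$ and $p=\lfloor n^{1/16}\rfloor$.

{\rm(i)} If $I'\ni x$ is any interval with $2^{-n-1}\le|I'|\le2^{-n}$, then
$|M(I')-M(I)|\le C\log n$. In particular $\Delta_n(x)\le C\log n$.

{\rm(ii)} $|M_{n+j}-M_n|\le Cp^2$ everywhere on $I$, for $0\le j\le p$.

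{\rm(iii)} $\|M_{n+p}-M_n\|_{L^2(I)}=\pi\sqrt p+O(\log n)$.
\end{lem}

\begin{proof}
By Proposition \ref{linear}, for large $l$ we have
$s_l=\sin\omega_l+O(\varepsilon_l)$ on $[x-2^{-l},x+2^{-l}]$. If $\omega_l(x)$ were
within $l^{-4}/8$ of $\pi\Z$, then $s_l$ would take opposite signs at
$x\pm l^{-4}2^{-l-1}$, contrary to \eqref{typ}. Hence $|s_l(x)|\ge C^{-1}l^{-4}$. Also
$|s_l'|\le C2^l$ within distance $2^{-l-1}$ of $x$, by Cauchy's estimate. The finitely
many remaining $s_l$ do not vanish at $x$. So by \eqref{un}, for large $k$,
$$
|V_k'|\le\Big|\frac{u_k'}{u_k}\Big|\le2\sum_{l<k}\Big|\frac{s_l'}{s_l}\Big|
\le Ck^42^k\qquad\text{on }[x-k^{-5}2^{-k},x+k^{-5}2^{-k}].
$$
Take $k=n-\lceil5\log_2n\rceil$. Then $V_k$ varies by $O(1)$ on
$J=[x-2^{-n},x+2^{-n}]$.

Let $j\ge0$, and let $I'\subset J$ be an interval with $|I'|\ge2^{-n-j-1}$. By
\eqref{tail}, $M(I')=\langle V_{n+j}\rangle_{I'}+O(1)$, and $\langle f_l\rangle_J=O(1)$
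for $l>n$. Write $V_{n+j}=V_k+\sum_{k<l\le n+j}f_l$, and apply \eqref{bmo} to each
$f_l$. We get
$$
M(I')=\langle V_n\rangle_J+O\big((j+1)(j+\log n)\big).
$$
This proves (i) and (ii). The same decomposition gives
$\|V_n-M(I)\|_{L^2(I)}=O(\log n)$.

We turn to (iii). Let $P$ denote averaging over the intervals of $\D_{n+p}$. By
\eqref{tail}, $M_{n+p}=PV_{n+p}+O(1)$. Hence
\begin{equation}\label{block}
\Big\|M_{n+p}-M_n-P\sum_{j=1}^pf_{n+j}\Big\|_{L^2(I)}=O(\log n).
\end{equation}
We compare $f_{n+j}$ with $\hat f_j:=f(2^j\omega_n)$, where
$$
f(\xi)=-2\log|1-e^{i\xi}|=2\sum_{l\ge1}\frac{\cos l\xi}l .
$$
On $\R$ we have $u_{l+1}\le4(1+u_l)u_l$ and $|t_{l+1}-t_l^2|=|t_{l+1}q_l|\le u_l$. So
by induction, on $I$,
$$
u_{n+j}\le5^j\varepsilon_n,\qquad|t_{n+j}-e^{i2^j\omega_n}|\le5^j\varepsilon_n
\qquad(0\le j\le p).
$$
The number $\eta=5^p\varepsilon_n$ decays faster than any power of $n$. Where
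$|1-e^{i2^j\omega_n}|>\sqrt\eta$, we have $f_{n+j}-\hat f_j=O(\sqrt\eta)$. The rest of
$I$ has relative measure $O(\sqrt\eta)$. Both functions are bounded in $L^4(I)$; for
$f_{n+j}$ this follows from \eqref{bmo} and \eqref{tail}. By H\"older's inequality,
$$
\|f_{n+j}-\hat f_j\|_{L^2(I)}=O(\eta^{1/8}).
$$
The Fourier series of $f$ shows that $f(\cdot+\xi)-f$ has norm $O(|\xi|^{1/2})$ in
$L^2([0,2\pi])$. Therefore $\|\hat f_j-P\hat f_j\|_{L^2(I)}\le C2^{(j-p)/2}$. Thus in
\eqref{block} we may replace $P\sum f_{n+j}$ by $\sum\hat f_j$.

The terms with $j\le\log_2p$ contribute $O(\log p)$ to the norm. The sum of the other
terms has period $O(|I|/p)$. So its mean square on $I$ is $1+O(1/p)$ times its mean
square over a period. By the Fourier series again, the mean of $\hat f_j\hat f_{j'}$
over a period is $\frac{\pi^2}3\,2^{-|j-j'|}$. Summing over $\log_2p<j,j'\le p$ gives
$\pi^2p+O(\log p)$, and (iii) follows.
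\end{proof}

From now on we regard $X$ as a probability space with the measure $\mu/\mu(X)$, and
we write $\E_\mu$ for the expectation.

\begin{prop}\label{qv}
For $\mu$-almost every $x\in X$, $Q_n(x)/n\to\pi^2$.
\end{prop}

\begin{proof}
Let $n_1=1$ and $n_{j+1}=n_j+p_j$, where $p_j=\lfloor n_j^{1/16}\rfloor$. Put
$R_j=Q_{n_{j+1}}-Q_{n_j}$. Let $x$ be typical, $j$ large, and $I=I_{n_j}(x)$. By
orthogonality of martingale differences and Lemma \ref{osc}(iii),
$\langle R_j\rangle_I=(\pi^2+o(1))p_j$. By Lemma \ref{osc}(ii) and \eqref{typ},
uniformly on $I$,
$$
M_{n_{j+1}}/M_{n_j}=1+O(n_j^{-1/8}),\qquad R_j\le Cp_j^5\le n_j^{1/3}.
$$
Therefore
$$
\E_\mu(R_j\mid\D_{n_j})(x)=\langle R_jM_{n_{j+1}}/M_{n_j}\rangle_I
=(\pi^2+o(1))p_j .
$$

Let $R_j'=R_j$ on those intervals of $\D_{n_j}$ throughout which $R_j\le n_j^{1/3}$,
and let $R_j'=0$ on the others. The variables $R_j'-\E_\mu(R_j'\mid\D_{n_j})$ are
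martingale differences bounded by $n_j^{1/3}$, and $\sum_jn_j^{2/3}/n_j^2<\infty$. By
the $L^2$ martingale convergence theorem and Kronecker's lemma, the sum of the first
$j$ of them is $o(n_j)$ almost surely. For typical $x$ and large $j$, we have
$R_j'=R_j$ on $I_{n_j}(x)$. Hence $Q_{n_j}\sim\pi^2n_j$ almost surely. Finally, $Q_n$
is nondecreasing and $n_{j+1}/n_j\to1$.
\end{proof}

\subsection{A law of the iterated logarithm}\

\begin{lem}\label{gauss}
For $0<d\le T$,
$$
\mu\{x\in X:M_n(x)\ge d\text{ and }Q_n(x)\le T\text{ for some }n\}
\le C(1+d^2/T)\,e^{-d^2/(2T)} .
$$
\end{lem}

\begin{proof}
Put $\theta=d/T\le1$. Under Lebesgue measure, the conditional mean of
$\sinh\theta M_{n+1}$ given $\D_n$ is $\sinh(\theta M_n)\cosh(\theta\Delta_n)$. So
$\sinh(\theta M_n)e^{-\theta^2Q_n/2}$ is a nonnegative supermartingale. Let $\tau$ be
the first $n$ as in the statement. Since $\xi/\sinh\theta\xi$ decreases for $\xi>0$,
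$$
\mu\{\tau<\infty\}=\int_{\{\tau<\infty\}}M_\tau\,dx
\le\frac{d\,e^{\theta^2T/2}}{\sinh\theta d}\int_X\sinh\theta M_0\,dx
\le\frac{C\theta d\,e^{\theta^2T/2}}{\sinh\theta d}.
$$
This is the required bound.
\end{proof}

For the lower bound we use Stout's theorem \cite{S}. Let $(N_n)$ be a martingale, and
let $\Sigma_n$ be the sum of the conditional variances of its first $n$ increments.
Suppose that $|N_n-N_{n-1}|\le\beta_n$ with $\beta_n$ predictable, and that almost
surely $\Sigma_n\to\infty$ and $\beta_n^2\log\log\Sigma_n/\Sigma_n\to0$. Then
$\limsup N_n/\sqrt{2\Sigma_n\log\log\Sigma_n}=1$ almost surely.

\begin{prop}\label{lil}
For $\mu$-almost every $x\in X$,
$$
\limsup_{n\to\infty}M_n(x)/\psi_n=\pi\sqrt2 .
$$
\end{prop}

\begin{proof}
Fix $\beta>1$. Apply Lemma \ref{gauss} with $T=\beta^j$ and $d^2=2\beta T\log\log T$.
The resulting bounds are $O(j^{-\beta}\log j)$, which is summable. By the
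Borel-Cantelli lemma and Proposition \ref{qv}, the upper limit is at most
$\beta\pi\sqrt2$ almost surely. Now let $\beta\to1$.

Under $\mu$, given $\D_n$, the increment $M_{n+1}-M_n$ equals $\pm\Delta_n$ with
probabilities $\frac12(1\pm\Delta_n/M_n)$. Hence
$$
N_n:=M_n-M_0-\sum_{k<n}\Delta_k^2/M_k\le M_n
$$
is a martingale under $\mu$. It satisfies $|N_{n+1}-N_n|\le2\Delta_n$, and
$\Sigma_n=\sum_{k<n}\Delta_k^2(1-\Delta_k^2/M_k^2)$. At typical points,
$\Delta_n=O(\log n)$ and $\Delta_n/M_n\to0$. So $\Sigma_n\sim\pi^2n$ almost surely, and
Stout's theorem gives the lower bound.
\end{proof}

\section{The Hausdorff measure of the spectrum}\label{sec-5}

\subsection{Identification of $\mu$}\

\begin{prop}\label{ident}
For every Borel set $A\subset X$, $\Hp(\Lambda\cap A)=\kappa\mu(A)$.
\end{prop}

\begin{proof}
Define
$$
D(x)=\limsup_{n\to\infty}\frac{\mu(I_n(x))}{\varphi(2^{-n})},\qquad
D^*(x)=\limsup_{I\ni x,\ |I|\to0}\frac{\mu(I)}{\varphi(|I|)},
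$$
where $I$ runs over all intervals. We use two standard facts about a Borel set
$A\subset X$ and a number $\beta>0$.

(a) If $D>\beta$ on $A$, then $\Hp(A)\le\mu(A)/\beta$. Indeed, take an open set
$O\supset A$ and $r>0$. The maximal dyadic intervals $I\subset O$ with $|I|<r$ and
$\mu(I)>\beta\varphi(|I|)$ are disjoint and cover $A$. For them
$\sum\varphi(|I|)\le\mu(O)/\beta$.

(b) If $D^*<\beta$ on $A$, then $\mu(A)\le\beta\Hp(A)$. Indeed, let $A_r$ be the set
of $x\in A$ such that $\mu(I)\le\beta\varphi(|I|)$ for all intervals $I\ni x$ with
$|I|<r$. The outer measure of $A_r$ is at most $\beta\Hp(A)$, and $A_r$ increases to
$A$ as $r\to0$.

By Proposition \ref{lil}, Lemma \ref{osc}(i) and \eqref{gauge}, there is a Borel set
$S\subset\Lambda\cap X$ of full $\mu$-measure in $X$ on which
$$
D=D^*=\pi\sqrt{2/\log2}=1/\kappa .
$$
So (a) and (b) give $\Hp(S\cap A)=\kappa\mu(A)$. It remains to show that
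$(\Lambda\cap X)\setminus S$ is $\Hp$-null. Its part where $D>0$ is null by (a). Its
part where $D=0$ is null by Proposition \ref{null}.
\end{proof}

\subsection{Return to the energy variable}\

The map $E$ is a homeomorphism from $[0,\pi]$ onto $[\rho-1,\rho+1]$, and a
diffeomorphism in the interior. We have
\begin{equation}\label{jac}
|E'(x)|=\frac{\rho\sin x}{E}=\frac{\sqrt{2-h_2(E)}}{2E}\le1,
\end{equation}
where the inequality follows from $E^2=(1+\rho\cos x)^2+\rho^2\sin^2x$.

\begin{proof}[Proof of Theorem \ref{main}]
For each $\beta>0$ we have $\varphi(\beta r)/\varphi(r)\to\beta$ as $r\to0$. So a
$\beta$-Lipschitz map multiplies $\Hp$ by at most $\beta$. Apply this to $E$ and its
inverse on short subintervals of $(0,\pi)$. With \eqref{Lambda} and Proposition
\ref{ident}, we get for Borel $A\subset[0,\pi]$,
\begin{equation}\label{final}
\Hp\big(\sigma(H_\lambda)\cap E(A)\big)=\kappa\int_A|E'|\,d\mu .
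\end{equation}
The same holds for $-E(A)$.

The measure $\mu$ is even, periodic and locally finite, has no atoms, and has support
$\Lambda$. So \eqref{final} gives (i). If $A$ is an interval, then by Proposition
\ref{measure} and \eqref{un},
$$
\int_A|E'|\,d\mu=\lim_{n\to\infty}\int_A|E'|V_n\,dx
=\lim_{n\to\infty}\int_{E(A)}\log(1+4/d_{n+1})\,dE .
$$
This gives (ii). Finally, $2-h_2=4E^2-(E^2-\lambda^2)^2$. By \eqref{jac} and
\eqref{final}, the integral in (iii) equals
$$
2\kappa\mu([0,\pi])=2\pi\kappa V_0=\sqrt{2\log2}\,\log(1+\lambda^{-2}).\qedhere
$$
\end{proof}

We can now check Remark \ref{coupling}. By \eqref{final},
$$
\Hp(\sigma(H_\lambda))=2\kappa\int_0^1\mu\{x\in[0,\pi]:|E'(x)|>\beta\}\,d\beta .
$$
This gives the first inequality there. Each set in the integrand is an interval,
because it is defined by the positivity of a concave quadratic in $\cos x$. The second
inequality then follows from \eqref{tail} with $n=0$ and $\int_0^\pi|E'|\,dx=2$.

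\begin{proof}[Proof of Theorem \ref{mink}]
It suffices to treat $r=2^{-n}$. By \eqref{Kn} and \eqref{jac}, the spectrum is covered
by at most $C2^nn^{-1/2}$ intervals of length $2^{-n}$. This gives the upper bound.

For the lower bound, fix a dyadic interval $J$ with $\mu(J)>0$ and with closure in
$(0,\pi)$. Apply Lemma \ref{gauss} with $T=10n$ and $d=\beta\sqrt n$. For large $n$,
$$
\mu\{M_n\ge\beta\sqrt n\}\le\mu\{Q_n>10n\}+C(1+\beta^2)e^{-\beta^2/20}.
$$
Since $\pi^2<10$, Proposition \ref{qv} shows that the right side is at most $\mu(J)/2$
for a large fixed $\beta$ and all large $n$. Hence
$\mu(J)/2\le\beta\sqrt n\,|K_n\cap J|$. So $\Lambda\cap J$ contains at least
$C^{-1}2^nn^{-1/2}$ points at mutual distance at least $2^{-n}$. Since $E$ is
bi-Lipschitz on $J$, the lower bound follows.
\end{proof}

\end{document}
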